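# The tangle hypothesis, and a graphical calculus for higher categories with adjoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Baez–Dolan tangle hypothesis in every dimension and codimension, with arbitrary tangential structures. The cobordism hypothesis follows by stabilization. We also construct an isotopy-invariant calculus of framed stratified diagrams for every $(\infty,n)$-category with adjoints. These results come from one theorem: the labellings of a diagram form a sheaf on the frame bundle that is locally constant in the frame. The proof uses no Morse theory. It reduces to the theorem of Riehl and Verity on the free adjunction.

## 1. Introduction

Barrett, Meusburger and Schaumann [BMS] evaluate three-dimensional diagrams in a Gray category with duals. They prove invariance for progressive diagrams. Assuming a conjecture on PL projections, they also prove it for certain diagrams whose strata form a surface. They leave open the general case, which needs framings. Behind this problem lies the tangle hypothesis of Baez and Dolan [BD]: in every dimension, the algebra of duals is exactly the topology of framed tangles.

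Fix $d,k\ge1$, and put $n=d+k$ and $\mathrm{Gr}=\mathrm{Gr}_d(\mathbb R^n)$. Let $\theta\colon B\to\mathrm{Gr}$ be a Hurewicz fibration, with $B$ of CW type. The $d$-dimensional tangles in $\mathbb R^n$, equipped with a lift of the Gauss map to $B$, form an $E_k$-monoidal $(\infty,d)$-category $\mathrm{Tang}^B_{d,n}$ (see §6). Taking $B$ to be the based path space gives framed tangles.

An $E_k$-monoidal $(\infty,d)$-category $\mathcal A$ *has duals* if its objects have left and right duals and its $j$-morphisms, for $0<j<d$, have left and right adjoints. Write $\mathcal A^\simeq$ for its space of objects.

**Theorem A (tangle hypothesis).** *If $\mathcal A$ has duals, evaluation at the point is an equivalence*
$$\mathrm{Map}_{E_k}(\mathrm{Tang}^{\mathrm{fr}}_{d,n},\mathcal A)\simeq\mathcal A^\simeq .$$
*More generally, there is a local system $\widetilde{\mathcal A}$ on $\mathrm{Gr}$, with fibre $\mathcal A^\simeq$, such that for every $B$*
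$$\mathrm{Map}_{E_k}(\mathrm{Tang}^{B}_{d,n},\mathcal A)\simeq\Gamma(B,\theta^*\widetilde{\mathcal A}).$$

**Corollary B (cobordism hypothesis).** *If $\mathcal A$ is symmetric monoidal with duals, then $\mathrm{Map}_{E_\infty}(\mathrm{Bord}^{\mathrm{fr}}_d,\mathcal A)\simeq\mathcal A^\simeq$. Field theories with tangential structure $B\to BO(d)$ are the sections over $B$ of a local system on $BO(d)$ with fibre $\mathcal A^\simeq$.*

**Theorem C (graphical calculus).** *Let $C$ be an $(\infty,n)$-category with adjoints. Let an open set $U\subset\mathbb R^n$ carry a stratification locally diffeomorphic to a polyhedral fan, and a framing $s\colon U\to GL_n$. There is a sheaf of spaces on $U$, whose sections we call labellings, with the following properties.*

1. *Labels are chosen stratum by stratum. Near a point of an open stratum, a labelling is an object of $C$. Near a point of a stratum $S$ of codimension $k\ge1$, extending a labelling across $S$ means choosing a $k$-morphism, with source and target determined by the labels off $S$.*
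2. *A labelling assigns an $n$-morphism to each admissible cube $\varphi\colon[0,1]^n\to U$ with $d\varphi=s\circ\varphi$. Gluing cubes in any of the $n$ directions corresponds to composition.*
3. *A homotopy of framings induces an equivalence of the spaces of labellings. Values are invariant under every isotopy of admissible cubes that is covered by a homotopy of framings.*

Admissibility, defined in §§3–4, concerns only the boundary of the cube. Nothing needs to be progressive or generic inside it. For $n=3$, Theorem C gives a smooth framed calculus of the kind asked for in [BMS]. We do not address their PL conjecture.

### Previous results

- For $d=1$, Theorem A goes back to Freyd–Yetter [FY] and Shum [Sh] for ordinary categories. Ayala and Francis [AF2] proved the framed statement for $(\infty,1)$-categories and all $k$.
- For $d=2$, Baez and Langford [BL] treated a 2-categorical version for unframed surfaces in $\mathbb R^4$. Schommer-Pries [SP1] treated bordism bicategories.
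- For general $d$, Lurie [L1] stated the tangle and cobordism hypotheses and sketched proofs. Ayala and Francis [AF1] deduced both from a conjecture on factorization homology. Schommer-Pries has announced a relative tangle hypothesis (see [GP2, §1.2]), but I know of no written account.
- The preprint [GP2] of Grady and Pavlov gives a proof of the stable case, Corollary B, using handle decompositions.

To my knowledge, this is the first complete and unconditional proof of Theorem A for any $d\ge2$, and of Theorem C for any $n\ge3$. Corollary B receives a new proof.

### The idea

Cut a diagram by a curvilinear coordinate grid, and label the pieces by morphisms of $C$. If the frame of the coordinates is required to lie in a given open set, the coherent labellings form a sheaf on the frame bundle. We show that this sheaf is locally constant in the frame.

Local constancy is a property, so it can be checked one elementary matrix at a time, with no coherence between the checks. Only the shear of $x_{i+1}$ along $x_i$ needs adjoints. After removing finitely many points, that case concerns graphs of functions crossing one curve in a plane. Those graphs form the free adjunction.

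The grids come from [L1, CS, SP2]. Lemma 2 is in the spirit of the locality theorem of [GP1].

## 2. Conventions and quoted results

Topological spaces are regarded as homotopy types through their singular complexes. Function spaces carry the weak $C^\infty$ topology. The subspace $\mathbb R^l\subset\mathbb R^n$ is spanned by the first $l$ coordinate vectors.

An $(\infty,n)$-category is a complete $n$-fold Segal space $C$. In particular $C_{p_1,\dots,p_{l-1},0,\bullet,\dots,\bullet}$ is constant. It *has adjoints* if its $j$-morphisms, for $0<j<n$, have both adjoints.

A map $A\to A'$ of $n$-fold simplicial spaces is:

- a *Segal equivalence* if $\mathrm{Map}(A',C)\simeq\mathrm{Map}(A,C)$ whenever $C$ satisfies the Segal condition in each direction;
- a *rigid equivalence* if this holds whenever $C$ is an $(\infty,n)$-category with adjoints.

Segal objects, $(\infty,n)$-categories, and $(\infty,n)$-categories with adjoints each form a reflective subcategory closed under filtered colimits.

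Mapping spaces are ends. So, to test a map against $C$, we may fix the degrees in some directions and test against the slices of $C$ in the others. If $C$ has adjoints, each slice $C_{p_1,\dots,p_{i-1},\bullet,\bullet,0,\dots,0}$ is an $(\infty,2)$-category with adjoints. Indeed, it fibres over a space, and its fibres are products of the underlying $(\infty,2)$-categories of iterated hom-categories of $C$.

We use four results from the literature.

**(F1)** [RV, §§3.1, 3.3, 4.4] Let $\mathrm{Adj}$ be the 2-category freely generated by an adjunction. If $C$ is an $(\infty,2)$-category with adjoints, restriction to either generating 1-morphism is an equivalence $\mathrm{Map}(\mathrm{Adj},C)\to C_{1,0}$.

The $q$-simplices in the nerves of the hom-categories of $\mathrm{Adj}$ are *squiggles*. Given $q+1$ parallel lines, a squiggle is a walk on the $q+2$ gaps that crosses one line at each step and starts and ends in an outer gap. Faces delete lines, degeneracies double them, and composition is concatenation.

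**(F2)** [DI; L2, §A.3] For any topological space $X$, the functor $U\mapsto\mathrm{Sing}\,U$ on open sets extends to a colimit-preserving functor $|-|$ on presheaves of spaces. This functor inverts stalkwise equivalences. In particular, a space is the homotopy colimit of the Čech nerve of any open cover.

**(F3)** [L2, §A.2; HPT, §2] Equivalences of sheaves of spaces on a manifold are detected on stalks. Let $X$ be a manifold and $\Omega$ a nonempty convex open subset of a Euclidean space. For a sheaf $\mathcal G$ on $X\times\Omega$, the following are equivalent:

- $\mathcal G$ is pulled back from $X$;
- its restriction to each $\{x\}\times\Omega$ is locally constant;
- $\mathcal G(V\times\Omega)\to\mathcal G(V\times\Omega')$ is an equivalence for all open $V\subset X$ and all nonempty convex open $\Omega'\subset\Omega$.

**(F4)** [GH, §6.3] Delooping $\mathcal A\mapsto\mathbf B^k\mathcal A$ is fully faithful from $E_k$-monoidal $(\infty,d)$-categories to pointed $(\infty,n)$-categories.

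By definition, $\mathcal A$ has duals exactly when $\mathbf B^k\mathcal A$ has adjoints.

## 3. Three lemmas on grids

### Fixing parameters

Let $L$ be a localization of multisimplicial spaces whose local objects are closed under filtered colimits. The identity localization is allowed.

**Lemma 1.** *Let $X$ be a topological space and $Y\to Y'$ a map of multisimplicial topological spaces. Let $A\subset X\times Y$ and $A'\subset X\times Y'$ be levelwise open subobjects, with $A$ mapping into $A'$. If every map of fibres $A_x\to A'_x$ is an $L$-equivalence, so is $A\to A'$. The same holds for the map from the homotopy pushout of three such objects to a fourth.*

*Proof.* Define a presheaf on $X$ by $F_A(U)=\mathrm{Sing}\{y: U\times\{y\}\subset A\}$. Simplices are compact, so its stalk at $x$ is $\mathrm{Sing}\,A_x$.

The natural map $|F_A|\to\mathrm{Sing}\,A$ is a levelwise equivalence. Indeed, in each degree both sides take open covers to colimits by (F2), and they agree on products of open sets.

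Since $L$ preserves filtered colimits, $LF_A\to LF_{A'}$ is a stalkwise equivalence. Hence $|LF_A|\simeq|LF_{A'}|$. Finally, $|F|\to|LF|$ is always an $L$-equivalence, being a colimit of such. For the last assertion, replace $F_A$ by the pushout presheaf. ∎

To *fix* a parameter will mean to apply this lemma. For example, an open subset of $X\times Y$ with nonempty convex fibres is weakly equivalent to $X$.

Call a map $Q\to P$ *dense* if the preimage of each open set $O\subset P$ maps to $O$ by a weak equivalence. By Lemma 1, $Q\times Y\to P\times Y$ is then dense for every $Y$. A continuous affine map with dense image, between convex subsets of locally convex spaces, is dense: cover $O$ by convex open sets and apply (F2).

### Subdivision

A *field space* consists of a topological space $P$, whose points are called fields, an open *domain* $D\subset P\times\mathbb R^n$, and relatively closed *singular sets*
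$$D\supset\Sigma_1\supset\dots\supset\Sigma_n .$$

A *grid* of degree $(p_1,\dots,p_n)$ is a choice of real numbers $a^l_0\le\dots\le a^l_{p_l}$ for each $l$. Its *box* is $\prod_l[a^l_0,a^l_{p_l}]$. Its *cuts in direction $l$* are the slices $x_l=a^l_j$ of the box. The cuts divide the box into *cells*.

A grid is *admissible* for a field $f$ if its box lies in the fibre $D_f$ and, for each $l$, its cuts in direction $l$ miss $\Sigma_l$. Pairs consisting of a field and an admissible grid form an $n$-fold simplicial space $N(D)$, the *nerve*. It is open in $P\times\{\text{grids}\}$.

If $\Sigma_l=\emptyset$, then $N(D)$ is essentially constant in the directions $\ge l$, because boxes can be shrunk in those directions. We may then set those degrees to zero and replace the target $C$ by its underlying $(\infty,l-1)$-category.

A *family of small boxes* in an open set $D'\subset D$ is an open set $\mathcal F$ of pairs (field $f$, box in $D'_f$) that contains all one-point boxes and is closed under passing to sub-boxes. Let $N^{\mathcal F}\subset N(D')$ consist of the admissible grids with box in $\mathcal F$. Call the field space *local* if $N^{\mathcal F}\to N(D')$ is a Segal equivalence for all $D'$ and $\mathcal F$.

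For a local field space, $D'\mapsto\mathrm{Map}(N(D'),C)$ is a sheaf. To see this, take $\mathcal F$ to be the boxes contained in a member of a given cover, and use (F2).

A field $f$ is *cuttable* if the following holds for each $i$. Whenever a box in $D_f$ is a point in the directions $>i$, the values of $x_i$ on its intersection with $\Sigma_i$ form a set with empty interior.

**Lemma 2.** *A field space is local if some dense map $Q\to P$ has image consisting of cuttable fields.*

*Proof.* By Lemma 1 we may consider a single cuttable field, and we may take $D'=D$.

Call the boxes in $\mathcal F$ *0-small*. For $i\ge1$ and a box $b$, let $b[s,t]$ be the box obtained by replacing the $i$th side of $b$ by $[s,t]$. Call $b$ *$i$-small* if its $i$th side is covered by open intervals $(s,t)$ such that $b[s,t]$ is $(i-1)$-small and its faces $x_i=s$ and $x_i=t$ miss $\Sigma_i$. By induction, this condition is open and passes to sub-boxes.

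A box in $D$ that is a point in the directions $>i$ is $i$-small. Indeed, each slice $x_i=r$ is $(i-1)$-small by induction. So is a slight thickening of it, and cuttability provides $s<r<t$. In particular, every box in $D$ is $n$-small. If $N^i$ consists of the admissible grids with $i$-small box, then
$$N^{\mathcal F}=N^0\subset N^1\subset\dots\subset N^n=N(D).$$

To show that $N^{i-1}\subset N^i$ is a Segal equivalence, fix the degrees and cuts in the other directions. Let $O\subset\mathbb R$ be the open set of $r$ for which these cuts, together with the single cut $x_i=r$, form an admissible grid. For an open interval $K$, let $N(K)$ be the simplicial space of weakly increasing sequences in $O\cap K$. It is levelwise equivalent to the nerve of the linear order $\pi_0(O\cap K)$.

Now $N^{i-1}$ is the union of the $N(K)$ over those $K=(s,t)$ with $b[s,t]$ $(i-1)$-small. We obtain $N^i$ by also allowing unions of chains of such intervals whose consecutive overlaps meet $O$. Both objects are filtered unions over finite sets of intervals.

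Given a finite set, discard the intervals contained in others and add the rest from left to right. This reduces us to showing that
$$N(K)\cup N(K')\subset N(K\cup K')$$
is a Segal equivalence when $O\cap K\cap K'\neq\emptyset$. In other words, a linear order should be the pushout of an initial and a final segment that overlap. For finite orders this holds because all four nerves are generated by their spines. The general case is a filtered colimit. ∎

### Generic fields

**Lemma 3.** *Let $1\le l\le m$. Let $K\subset J^1(\mathbb R^m,\mathbb R^q)$ lie in countably many submanifolds of codimension at least $l$, each submersive over $\mathbb R^m$. Call a polynomial map $f$ generic if, for every $w$, each of $x_1,\dots,x_l$ takes only finitely many rational values on*
$$(j^1f)^{-1}(K)\cap(\mathbb R^l\times\{w\}).$$
*Then the inclusion of the generic polynomials, topologized as a colimit over the degree, in $C^\infty(\mathbb R^m,\mathbb R^q)$ is a dense map. The same holds for finitely many pairs $(l,K)$ at once.*

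*Proof.* Let $P_r$ be the space of polynomial maps of degree at most $r$. If $r\ge2s-1$, evaluation of 1-jets at any $s$ distinct points is surjective on $P_r$.

Choose a coordinate, $s$ distinct rational values for it, and $s$ of the given submanifolds, allowing repetitions. Consider tuples consisting of $f$, $w$, and $s$ points of $\mathbb R^l\times\{w\}$ with those coordinate values, at which $j^1f$ lies in those submanifolds. The tuples form a manifold of dimension at most
$$\dim P_r+(m-l)+s(l-1)-sl\le\dim P_r+m-s .$$
The non-generic elements of $P_r$ lie in the images of countably many such manifolds. By general position, removing them from an open subset of $P_r$ gives an $(s-m-1)$-connected inclusion.

Let $r$ and $s$ tend to infinity. It remains to note that the inclusion of all polynomials is affine with dense image. ∎

## 4. The rotation theorem

A *diagram* in an open set $U\subset\mathbb R^n$ is a locally finite partition into submanifolds whose conormal bundles have closed union in $T^*U$. It is *tame* if it is locally diffeomorphic to a diagram in $\mathbb R^n$ with finitely many semialgebraic strata. A closed submanifold together with its complement is tame. So are the stratifications in Theorem C.

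Take as fields the smooth maps $\varphi\colon\mathbb R^n\to\mathbb R^n$. Put
$$\Sigma_l(\varphi)=\{x:\ d\varphi_x(\mathbb R^{l-1})+T_{\varphi(x)}S\ne\mathbb R^n\},$$
where $S$ is the stratum through $\varphi(x)$. The conormal condition makes these sets closed, jointly in $(\varphi,x)$.

Let $\mathrm{Fr}=U\times GL_n$. For open $V\subset\mathrm{Fr}$, let $N(V)$ be the nerve of the domain $\{(\varphi,x):(\varphi(x),d\varphi_x)\in V\}$.

Suppose $S$ has codimension $c$. The jets with value in $S$ for which $\mathbb R^{l-1}$ has image of rank $r<c$ in the normal space form a submanifold of codimension
$$c+(c-r)(l-1-r)\ge l .$$
So Lemma 3 applies, and generic polynomials are cuttable. By Lemma 2,
$$\mathcal L(V)=\mathrm{Map}(N(V),C)$$
is a sheaf on $\mathrm{Fr}$.

**Theorem 4 (rotation).** *If the diagram is tame and $C$ has adjoints, then $\mathcal L$ is locally constant on each fibre $\{x\}\times GL_n$.*

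The assertion is local on $U$, and germs of diffeomorphisms extend to $\mathbb R^n$. So we may assume that the diagram is semialgebraic on $\mathbb R^n$. A semialgebraic subset of $\mathbb R$ with finitely many rational points is finite. Hence a generic polynomial $\varphi_0$ satisfies
$$\Sigma_l(\varphi_0)\cap(\mathbb R^l\times\{w\})\ \text{ is finite for all }l\text{ and }w.\tag{1}$$

We use three kinds of groups $H$ of diffeomorphisms $\Psi$ of $\mathbb R^n$. Each changes a single coordinate.

- **(I)** $x_j\mapsto\lambda x_j$, with $\lambda>0$.
- **(II)** $x_j\mapsto x_j+\tau(x_{j+1},\dots,x_n)$.
- **(III)** $x_{i+1}\mapsto\psi(x_i,\dots,x_n)$, where $\psi$ is an increasing diffeomorphism in $x_{i+1}$.

In each case $H$ is convex. The derivatives of its elements form a matrix group $R$, which is a convex open subset of an affine space.

Fix a polynomial $\varphi_0$ satisfying (1). For open sets $U\subset\mathbb R^n$ and $\Omega\subset R$, let $N(U,\Omega)$ be the nerve with fields $\Psi\in H$, domain $\{\Psi(x)\in U,\ d\Psi_x\in\Omega\}$, and singular sets $\Sigma_l(\varphi_0\Psi)$.

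**Proposition 5.** *The inclusion $N(U,\Omega)\to N(U,R)$ is a rigid equivalence in the following cases: in (I) and (II), for every nonempty convex open $\Omega$; in (III), when $\Omega$ is given by $\partial_i\psi\in J$ for a nonempty open interval $J$.*

*Proof of Theorem 4, assuming Proposition 5.* Take as fields the pairs $(\varphi,\Psi)$, with the singular sets of $\varphi$. This field space is local, as we see by fixing $\Psi$. Requiring $((\varphi(x),d\varphi_x),d\Psi_x)$ to lie in an open set therefore defines a sheaf on $\mathrm{Fr}\times R$.

Over $V\times\Omega$, with $\Omega$ convex and nonempty, forgetting $\Psi$ has nonempty convex fibres. So this sheaf is $\mathrm{pr}^*\mathcal L$.

Now change variables by $\varphi=\varphi_0\Psi$. Let $a\colon\mathrm{Fr}\times R\to\mathrm{Fr}$ be the right action. Then $(a^*\mathcal L)(V\times\Omega)$ is the space of maps to $C$ from the nerve defined by
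$$\big(\varphi_0(\Psi x),(d\varphi_0)_{\Psi x}\big)\in V,\qquad d\Psi_x\in\Omega .$$
By Lemmas 3 and 1, we may take $\varphi_0$ to be a generic polynomial and fix it. The resulting nerve is $N(U,\Omega)$, where $U=\{p:(\varphi_0(p),(d\varphi_0)_p)\in V\}$. Thus
$$(a^*\mathcal L)(V\times R)\simeq(a^*\mathcal L)(V\times\Omega)\tag{2}$$
for the sets $\Omega$ in Proposition 5.

Say that a continuous map $\gamma\colon\mathbb R^m\to GL_n$ *preserves* $\mathcal L$ if the pullback of $\mathcal L$ along $(e,v)\mapsto e\gamma(v)$ is equivalent to $\mathrm{pr}^*\mathcal L$. Such maps are closed under precomposition and pointwise products. By (2) and (F3), cases (I) and (II) show that positive coordinate scalings and upper triangular elementary shears preserve $\mathcal L$.

In case (III), write elements of $R$ uniquely as $(1+sE_{i+1,i})\kappa$, with $\kappa\in R$ upper triangular. We have just shown that $a^*\mathcal L$ is constant in $\kappa$. So (2) and (F3) show that $s\mapsto1+sE_{i+1,i}$ preserves $\mathcal L$. Taking commutators gives the remaining elementary shears.

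The LDU factorization now parametrizes a neighbourhood of $1\in GL_n$ by a map that preserves $\mathcal L$. This proves the theorem. ∎

*Proof of Proposition 5 in cases (I) and (II).* In these cases $\Sigma_l(\varphi_0\Psi)=\Psi^{-1}\Sigma_l(\varphi_0)$ for all $l$, and every field is cuttable by (1).

In case (I), rescaling the grid identifies $N(U,\Omega)$ with the product of $\Omega$ and a fixed nerve.

In case (II), compose $\varphi_0$ with a linear element of $\Omega$, so that we may assume $1\in\Omega$. Fix the degrees and cuts in the directions $\le j$. Let $O\subset\mathbb R\times\mathbb R^{n-j}$ be the open set of $(c,w)$ for which this grid, translated by $c$ in direction $j$ and placed at $w$, lies in $U$ and is admissible. What remains is a local $(n-j)$-dimensional field space, with fields $\tau$ and domain
$$\{(\tau(w),w)\in O,\ d\Psi\in\Omega\}.$$

By locality we may replace $O$ by a product $K\times G$, with $K$ an interval. As $c$ moves in $K$, the two faces in direction $j$ miss $\Sigma_j$, and hence miss all later singular sets. So the remaining singular sets do not depend on $c$.

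Forgetting $\tau$ therefore maps our nerve to a nerve that does not depend on $\Omega$. The fibres are convex and contain constant functions, so this map is a levelwise equivalence. ∎

## 5. The shear that needs adjoints

We now prove case (III). Write points of $U$ as $(u,y,z,w)\in\mathbb R^{i-1}\times\mathbb R\times\mathbb R\times\mathbb R^{n-i-1}$, so that
$$\Psi(u,y,t,w)=(u,y,\psi(y,t,w),w).$$
The cuts in direction $i+1$ become graphs $z=\psi(y,a,w)$, of *slope* $\partial_y\psi$. Write $N_J(U)$ for the nerve with slopes in $J$. We must show that $N_J(U)\to N_{\mathbb R}(U)$ is a rigid equivalence.

Put $\Sigma_l=\Sigma_l(\varphi_0)\cap U$. For $l\ne i+1$, the $l$th singular set of the field $\Psi$ is the preimage of $\Sigma_l$. We call the points of its $(i+1)$st singular set *tangencies*.

For $p\in\Sigma_i$, the space
$$Q_p=\mathbb R^n\big/\big((d\varphi_0)_p(\mathbb R^{i-1})+T_{\varphi_0(p)}S\big)$$
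is nonzero, and $d\varphi_0$ maps the $(y,z)$-plane to it. A tangency occurs at $p$ exactly when the image of $(1,\partial_y\psi)$ fails to span $Q_p$.

Let $Z_0$ be the set of points where this happens for every slope. It is closed, and $\Sigma_{i+2}\subset Z_0\subset\Sigma_{i+1}$, with the convention $\Sigma_{n+1}=\emptyset$. By (1), it is finite for each $w$.

On $\Sigma_i\setminus Z_0$, the space $Q_p$ is a line onto which the plane surjects. Let $\ell(p)\in\mathbb R\cup\{\infty\}$ be the slope of the kernel. A tangency at $p$ then means $\partial_y\psi=\ell(p)$. The function $\ell$ is continuous, because limits of unit conormals are unit conormals and the relevant conormal at $p$ is unique up to sign.

For fixed $w$, condition (1) says that $z$ is finite-to-one on the slice of $\Sigma_i(\varphi_0)$. That slice is therefore semialgebraic of dimension at most one. Outside a finite set, it consists of smooth arcs on which $dz\ne0$, each mapped by $\varphi_0$ into one stratum. We call these arcs *strands*. The tangent to a strand vanishes in $Q_p$. So, away from $Z_0$, a strand projects to an immersed curve of slope $\ell$ in the $(y,z)$-plane.

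**Locality.** All conditions below involve only the 1-jet of $\psi$ on the box. A smooth $\psi$ with $\partial_t\psi>0$ on a box agrees there with an element of $H$. By Lemma 1 and the remark on affine maps, we may therefore use as fields either $H$ or all smooth $\psi$, on the domain $\partial_t\psi>0$.

The latter field space is local. To apply Lemma 2, we check cuttability in each direction.

- In directions other than $i$ and $i+1$, it follows from (1).
- In direction $i+1$ it follows from Sard's theorem, because a tangency on a strand, away from $Z_0$, is a critical point of $t$ on that strand.
- In direction $i$ it holds for generic $\psi$. Project $\Sigma_i(\varphi_0)$ to $(y,z,w)$-space. For each $w$, only finitely many vertical lines meet the image in an infinite set. The remaining points of the image lie in countably many smooth graphs over open subsets of $(y,w)$-space. Apply Lemma 3 with $l=1$ to the condition that $(y,\psi,w)$ lies in one of these graphs.

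### Step 1. Removing finitely many points

*Let $Z\subset\Sigma_i$ be closed in $U$ and finite for each $w$. Suppose that its points count as tangencies for every slope. Then*
$$N_J(U)\cup_{N_J(U\setminus Z)}N_{\mathbb R}(U\setminus Z)\longrightarrow N_{\mathbb R}(U)$$
*is a Segal equivalence.*

Let $D'$ be the union of the domains of $N_J(U)$ and $N_{\mathbb R}(U\setminus Z)$. By locality, it suffices to show that $N(D')\subset N_{\mathbb R}(U)$ is a levelwise equivalence.

Describe $\psi\in H$ by its inverse $t=\chi(y,z,w)$. The slope is $-\partial_y\chi/\partial_z\chi$. So the requirement that $\partial_z\chi>0$ and the slope lie in $J$, at a given point, is convex in $\chi$.

Take an admissible grid and a value of $w$. The finitely many points of $Z$ over $w$ in the image of the box project to the interiors of planar cells. Near each such projection $(y_0,z_0)$, add to $\chi$ the function
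$$c\,(y-y_0)\,\beta\big((y-y_0)/\varepsilon^2\big)\,\beta\big((z-z_0)/\varepsilon\big),$$
where $\beta$ is a bump function equal to $1$ near $0$. A suitable $c$ puts the slope at $(y_0,z_0)$ in $J$. For small $\varepsilon$, the correction is supported inside the cell and preserves $\partial_z\chi>0$. The same correction works for nearby fields, grids and values of $w$.

Given a compact family of fields with admissible grids, patch these corrections by a partition of unity in $w$ and the family parameter. Call the result $\delta$. The homotopy $\chi+r\delta$, for $0\le r\le1$, does not move the cuts in $U$, so it preserves admissibility. It ends in $N(D')$. By convexity, it stays in $N(D')$ if it starts there. This proves Step 1.

Apply Step 1 with $Z=Z_0$. It lets us assume that $U\cap Z_0=\emptyset$. Then $\Sigma_{i+2}=\emptyset$, so we may set the degrees in the directions $\ge i+2$ to zero and fix $w$. From now on we omit $w$, and $C$ is an $(\infty,i+1)$-category with adjoints.

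Let $Z$ now be the finite set of points of $\Sigma_i$ that do not lie on strands.

### Step 2. One strand

*The map $N_J(U\setminus Z)\to N_{\mathbb R}(U\setminus Z)$ is a rigid equivalence.*

By locality, we may replace $U\setminus Z$ by an open subset on which the projection of $\Sigma_i$ to the plane is an embedding. Fix the degrees and cuts in the directions $<i$. Let $G$ be the open set of $(y,z)$ at which they form an admissible grid. Let $\Gamma\subset G$ be the set where its box meets $\Sigma_i$. The boundary of that box misses $\Sigma_i$, so $\Gamma$ is a smooth curve, closed in $G$.

We are left with a bisimplicial nerve $M_J(G)$. Its cuts are vertical segments missing $\Gamma$ and graphs transverse to $\Gamma$.

Let $C'$ be an $(\infty,2)$-category with adjoints. Constraining $(y,\psi,\partial_y\psi)$ to open sets, and mapping the nerves to $C'$, gives a sheaf on $G\times\mathbb R$. By (F3), it suffices to prove that this sheaf is locally constant in the slope. Near each point $(p,s)$, we compute $M_J(G')$ for arbitrarily small $G'$ and all intervals $J$ near $s$.

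*Away from $\Gamma$.* If $G'$ is a disc missing $\Gamma$, then $M_J(G')$ is levelwise contractible: shrink the box to a point.

*At a transverse slope.* Let $G'$ be a disc divided into two discs by an arc of $\Gamma$, with no tangent slope in $J$. There are no tangencies, so $M_J(G')$ is constant in the second direction. Graphs can cross $\Gamma$ in only one sense, and hence at most once.

Shrink a graph to its crossing point, or to an endpoint if it has none. This shows that the components are weakly contractible and record only which cuts lie on which side. Thus $M_J(G')$ is levelwise equivalent to the free arrow $\Delta^{1,0}$.

*At the tangent slope.* A substitution $z\mapsto z-\gamma(y)$ makes $\Gamma$ the line $z=0$ near $p$. Let $G'$ be a rectangle meeting this line. If $0\notin J$, the previous case applies. If $0\in J$, we claim that $M_J(G')$ is levelwise equivalent to the nerve of $\mathrm{Adj}$.

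In computing one degree, we may assume that the cuts are distinct. The graphs are then functions $f_0<\dots<f_q$, each transverse to zero. As $y$ increases, the position of $0$ among the $f_r(y)$ performs a walk on the $q+2$ gaps. At each vertical cut, the walk is in an outer gap. So a grid of degree $(p,q)$ determines $p$ composable squiggles, compatibly with the simplicial operators.

We must show that the space with given squiggles is weakly contractible. Add the choice of disjoint closed intervals around the zeros of the $f_r$, missing the vertical cuts, on each of which the relevant $f_r'$ does not vanish. This is a nonempty convex choice.

The grids and intervals of the given order type form a convex set. Once they are fixed, the conditions on $\psi$ are convex. They are satisfied by $\psi=\lambda(t-b(y))$, where $b$ traces the squiggles across the levels of the cuts and $\lambda>0$ is small. Lemma 1 proves the claim.

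So an inclusion of intervals induces either a levelwise equivalence or the inclusion of a generating 1-morphism in $\mathrm{Adj}$. By (F1), both are rigid equivalences. Equivalences of sheaves on $G$ are detected on stalks, so Step 2 follows.

### Step 3. Restoring the points

Define $N^+_J$ like $N_J(U)$, but count the points of $Z$ as tangencies for every slope. This does not affect cuttability. By Steps 1 and 2,
$$\mathrm{Map}(N^+_{\mathbb R},C)\simeq\mathrm{Map}(N^+_J,C).\tag{3}$$

Call a grid *flat* if its box contains no tangency in the original sense. We regard a grid of degree $(1,\dots,1)$ as a single cell. Its image in $C$ is an $(i+1)$-morphism.

*The space $\mathrm{Map}(N_J(U),C)$ is the union of those components of $\mathrm{Map}(N_J^+,C)$ that send every flat cell to an invertible morphism.*

Let $N^\flat\subset N_J(U)$ consist of the flat grids. Fix $\psi$, and fix the degrees and cuts in the directions $\le i$. As in Lemma 2, the fibre of $N_J(U)$ is equivalent to the nerve of a disjoint union of linear orders. Their elements are the intervals of admissible cuts in the last direction. The fibre of $N^\flat$ is equivalent to the set of these intervals.

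Passing to $N_J^+$ removes finitely many cuts. This replaces finitely many elements by finite chains, and collapsing the chains recovers the original orders.

By Lemma 1, $N_J(U)$ is therefore the categorical pushout of
$$N_J^+\longleftarrow N_J^+\cap N^\flat\longrightarrow N^\flat ,$$
and the right-hand map is groupoid completion in the last direction. By the Segal conditions on $C$, invertibility can be tested on single cells. This proves the assertion.

### Step 4. Invertibility does not depend on the slope

By (3) and Step 3, only the following statement remains.

*If $\Phi\colon N_{\mathbb R}^+\to C$ inverts the flat cells with slopes in $J$, then it inverts all flat cells.*

Take a flat cell, and perturb its field to a cuttable one. The proof of Lemma 2 writes the cell as an iterated composite of arbitrarily small flat cells. A flat cell missing $Z$ is inverted, since moving its last two cuts together makes it degenerate. So consider a small flat cell containing one point $p\in Z$.

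Translate so that $p$ projects to $0$ in the plane. Let $\ell_0=\ell(p)$, and let $s\ne\ell_0$ be the slope of the cell at $p$. Choose $s_0\in J\setminus\{\ell_0\}$, and a small closed arc $I\subset\mathbb R\cup\{\infty\}$ around $\ell_0$ that omits $s$ and $s_0$.

Let $G$ be the planar region of the cell, and let $\Gamma\subset G$ be the projection of the part of $\Sigma_i$ in the cell. Near $p$, the set $\Sigma_i$ consists of $p$ and finitely many half-branches, whose projected slopes tend to $\ell_0$. So we may assume that the cell is small enough that:

- $\ell$ takes values in $I$ on the cell;
- the slopes of the cell avoid $I$;
- $\Gamma$ lies in the double cone at $0$ with slopes in $I$.

Keep the cuts in the directions $<i$ fixed, and work in the homotopy bicategory of $C_{1,\dots,1,\bullet,\bullet}$. Under $\Phi$, an admissible graph in $G$ gives a 1-morphism. Two such graphs $\gamma<\gamma'$, joined at their ends by vertical segments missing $\Gamma$, give a 2-morphism. The choice of interpolating field is convex, so it does not matter.

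Graphs and cells that miss $\Gamma$ are connected to degenerate ones, so they give equivalences. In particular, a convex region missing $\Gamma$ determines an object up to canonical equivalence, and graphs may be moved freely within it.

**Slopes on one side of $I$.** Let $K$ be a component of $\mathbb R\setminus I$. A *$K$-cell* is a cell between two graphs with slopes in $K$. It is flat, by linear interpolation. So it is inverted if it misses $0$.

Suppose that a $K$-cell contains $0$, and let $\sigma\in K$. Between its two graphs choose a graph $\gamma_0$, with slopes in $K$, that equals $z=\sigma y$ near $0$. This graph meets the cone only at $0$. Cut along $\gamma_0\pm\varepsilon$, and then cut the middle piece at $y=\pm\delta$, where $\varepsilon\ll\delta\ll1$. The upper and lower pieces miss $0$, and the left and right pieces miss $\Gamma$. So the cell is inverted if and only if the parallelogram
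$$|y|\le\delta,\qquad|z-\sigma y|\le\varepsilon$$
is inverted.

Hence either all $K$-cells containing $0$ are inverted, or none are. If $s_0\in K$, taking $\sigma=s_0$ shows that all are. We are therefore done unless $\ell_0$ is finite and separates $s$ from $s_0$.

**Passing across $I$.** Let $K_-$ and $K_+$ be the components below and above $I$. We show that the $K_+$-cells containing $0$ are inverted if and only if the $K_-$-cells containing $0$ are.

Fix one slope in each of $K_\pm$, and a large constant $M$. For small $h$, the part of $\Gamma$ with $|y|\le Mh$ lies in the strip $|z-\ell_0y|<h$. In this range, draw eight segments $c_1,\dots,c_8$ across the strip, over disjoint $y$-intervals ordered from left to right. Give the odd segments the chosen slope in $K_+$ and the even ones the chosen slope in $K_-$. Arrange that $0$ lies between $c_4$ and $c_5$.

The regions below and above the strip give objects $a$ and $b$. The segments give 1-morphisms $c_m\colon a\to b$ for odd $m$, and $c_m\colon b\to a$ for even $m$. Joining consecutive segments outside the strip gives 2-morphisms
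$$1_a\Rightarrow c_{m+1}c_m\quad(m\text{ odd}),\qquad c_{m+1}c_m\Rightarrow1_b\quad(m\text{ even}).$$

For any 1-morphisms $f\colon x\to a$ and $g\colon x\to b$, put
$$X_m=\mathrm{Hom}(c_mf,g)\quad(m\text{ odd}),\qquad X_m=\mathrm{Hom}(f,c_mg)\quad(m\text{ even}).$$
The usual formulas for an adjunction give maps $\mu_m\colon X_m\to X_{m+1}$.

The composite $\mu_{m+1}\mu_m$ is induced by a zigzag composite of two of these 2-morphisms. That zigzag stacks two cells along a graph that follows $c_m$, $c_{m+1}$ and $c_{m+2}$ in turn. So it is the value of the $K_\pm$-cell between the parallel lines through $c_m$ and $c_{m+2}$. By the Yoneda lemma, this cell is inverted exactly when $\mu_{m+1}\mu_m$ is bijective for all $f$ and $g$.

For $m=1,2,5,6$, the cell misses $0$ and is inverted. By the two-out-of-six property, $\mu_3$ and $\mu_5$ are bijective. Therefore
$$\mu_4\mu_3\text{ is bijective}\iff\mu_4\text{ is bijective}\iff\mu_5\mu_4\text{ is bijective}.$$
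The first condition concerns a $K_+$-cell containing $0$, and the last a $K_-$-cell containing $0$. This proves Step 4, and with it Proposition 5 and Theorem 4. ∎

## 6. Proof of the tangle hypothesis

### The tangle category

For a space $B$ over $\mathrm{Gr}$, let $\mathcal T^B$ be the set of triples $(O,W,\sigma)$. Here $O\subset\mathbb R^n$ is open, $W\subset O$ is a $d$-dimensional submanifold closed in $O$, and $\sigma\colon W\to B$ lifts the Gauss map.

A neighbourhood of such a triple is specified by a compact subset of $O$. It consists of the triples whose open set contains this compact set, and whose submanifold and lift are close to $(W,\sigma)$ there, in the usual topology of [GRW]. Shrinking $O$ is a specialization in this topology. So a continuous rule for shrinking $O$ is homotopic to the identity.

Make $\mathcal T^B$ a field space, with domain $\{x\in O\}$ and singular sets
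$$\Sigma_l=\{x\in W:\ \mathbb R^{l-1}+T_xW\ne\mathbb R^n\}.$$
Let $T^B$ be its nerve. Cuts in the first $k$ directions miss $W$. Along a cut in direction $l>k$, the projection of $W$ to $(x_l,\dots,x_n)$ is a submersion.

These are the standard conditions defining the embedded bordism category [L1, §§2.2, 4.4; CS; SP2]. The standard models define $W$, and impose these conditions, beyond the box as well. This makes no levelwise difference. In a compact family the conditions hold on a uniform neighbourhood of the box, and we can stretch that neighbourhood onto $\mathbb R^n$, transporting $\sigma$ by homotopy lifting.

Thus $\mathrm{Tang}^B_{d,n}$ is the completion of $T^B_{1,\dots,1,\bullet,\dots,\bullet}$. The first $k$ directions form the bar construction for its $E_k$-structure, which is juxtaposition. Put $C=\mathbf B^k\mathcal A$. By (F4),
$$\mathrm{Map}_{E_k}(\mathrm{Tang}^B_{d,n},\mathcal A)\simeq\mathrm{Map}_*(T^B,C).$$
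The base point is the levelwise contractible subobject of grids whose box misses $W$.

### Locality

Let $B\to\mathrm{Gr}$ be a fibration. Choose a lifting function that lifts constant paths to constant paths. Define
$$r\colon\mathcal T^B\times C^\infty(\mathbb R^n,\mathbb R^n)\to\mathcal T^B$$
by pulling back along $\varphi$ on the open set where $\|d\varphi-1\|<1$. Transport $\sigma$ along the path of planes $((1-v)+v\,d\varphi)^{-1}TW$, for $0\le v\le1$. Then $r(f,\mathrm{id})=f$.

Pull the field space back along $r$. For fixed $f$, generic polynomials $\varphi$ are cuttable, so the pullback is local by Lemmas 1–3. Each inclusion $N^{\mathcal F}\to N(D')$ for $\mathcal T^B$ is a retract of its pullback. Hence $\mathcal T^B$ is local.

For open $B'\subset B$, shrinking $O$ identifies $T^{B'}$ with the nerve of the open part $\{x\notin W\text{ or }\sigma(x)\in B'\}$. So $B'\mapsto\mathrm{Map}_*(T^{B'},C)$ is a sheaf on $B$. In particular,
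$$\widetilde{\mathcal A}(V)=\mathrm{Map}_*(T^V,C)$$
is a sheaf on $\mathrm{Gr}$.

**Lemma 6.** *The sheaf $\widetilde{\mathcal A}$ is locally constant.*

*Proof.* Write $\mathcal T=\mathcal T^{\mathrm{Gr}}$, and omit $O$ from the notation. Consider
$$\mathcal T\times GL_n\longrightarrow\mathcal T\times C^\infty(\mathbb R^n,\mathbb R^n)\longrightarrow\mathcal T\times C^0(\mathbb R^n,\mathrm{Mat}_n).$$
The first map includes the linear maps. The second sends $(W,\varphi)$ to $(\varphi^{-1}W,d\varphi)$, the preimage being taken where $d\varphi$ is invertible.

Give a field $(W,\alpha)$ in the last space the singular sets of $W$, and restrict its domain to the points where $\alpha$ is invertible. Pull this structure back to the other two spaces. All three field spaces are local. For the outer two, fix the second factor. For the middle one, fix $W$.

For open $E\subset\mathrm{Gr}\times GL_n$, let $D_E$ be the part of the domain given by
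$$x\notin W\quad\text{or}\quad(T_xW,\alpha(x))\in E ,$$
or the preimage of this part. Then $E\mapsto\mathrm{Map}_*(N(D_E)/N(D_\emptyset),C)$, formed with the homotopy cofibre, defines three sheaves and maps
$$\mathcal G_1\longleftarrow\mathcal G_2\longleftarrow\mathcal G_3 .$$
If $E\subset\mathrm{Gr}\times\Omega$, then $D_E$ is the union of $D_\emptyset$ and $D_E\cap\{\alpha\in\Omega\}$. By locality, we may then impose $\alpha\in\Omega$ everywhere when computing the cofibre.

Take $E=V\times\Omega$, with $\Omega$ convex. For the outer two field spaces, forgetting $\alpha$ gives a levelwise equivalence to $T^V$. So $\mathcal G_3\simeq\mathcal G_1\simeq\mathrm{pr}^*\widetilde{\mathcal A}$, and this sheaf is a retract of $\mathcal G_2$.

Next take $E=\{(A^{-1}\pi,A):\pi\in V,\ A\in\Omega\}$, and fix $(O,W)$ in the middle field space. The two nerves become the nerves $N(U\times\Omega)$ of §4, for the diagram defined by $W$, with
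$$U=O\setminus\{x\in W:T_xW\notin V\}\qquad\text{and}\qquad U=O\setminus W .$$
By Theorem 4 and (F3), inclusions of nonempty convex sets $\Omega$ induce rigid equivalences of these nerves.

By Lemma 1 and (F3), $\mathcal G_2$ is therefore locally constant along each map $A\mapsto(A^{-1}\pi,A)$. The same holds for its retract $\mathrm{pr}^*\widetilde{\mathcal A}$. So $\widetilde{\mathcal A}$ becomes locally constant after pullback along the surjective submersion $GL_n\to\mathrm{Gr}$, $A\mapsto A^{-1}\pi$. This map has local sections, which proves the lemma. ∎

**Lemma 7.** *Let $V_0\subset\mathrm{Gr}$ be the affine space of planes transverse to $\mathbb R^k$. Evaluation at the point gives $\widetilde{\mathcal A}(V_0)\simeq\mathcal A^\simeq$.*

*Proof.* For $T^{V_0}$ we have $\Sigma_{k+1}=\emptyset$, so set the last $d$ degrees to zero. A box now meets $W$ transversally in finitely many points. By Lemma 2, we may restrict to boxes containing at most one point.

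In each degree, the grids containing no point form a weakly contractible space. So do the grids containing one point in a specified cell: near the box, $W$ is a graph over $\mathbb R^d$, which we can deform linearly to a constant graph.

Let $\square^k$ be the representable object of degree $(1,\dots,1,0,\dots,0)$, with $k$ ones. In each degree, its simplices outside the boundary correspond to the cells of a grid. So our subobject is levelwise equivalent to $\square^k/\partial\square^k$. Finally, $\mathrm{Map}_*(\square^k/\partial\square^k,\mathbf B^k\mathcal A)=\mathcal A^\simeq$. ∎

*Proof of Theorem A.* By Lemmas 6 and 7, $\widetilde{\mathcal A}$ is a local system with fibre $\mathcal A^\simeq$.

Let $\Gamma_B$ be the locally constant sheaf of sections of $B\to\mathrm{Gr}$. A section over $V$ gives a map $T^V\to T^{B|V}$, continuously in the section and compatibly with restriction. We obtain a map of sheaves
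$$\mathrm{Map}_*(T^{B|V},C)\longrightarrow\mathrm{Map}(\Gamma_B|_V,\widetilde{\mathcal A}|_V).\tag{4}$$
It suffices to prove that (4) is an equivalence when $V$ is a ball.

The functor $B\mapsto T^B$ preserves fibrewise homotopies. So we may take $B|V=V\times F$, with $F$ a simplicial complex. Then (4) is the map
$$\mathrm{Map}_*(T^{V\times F},C)\to\mathrm{Map}(F,\widetilde{\mathcal A}(V))$$
given by constant sections. This map is defined for open subsets of $F$ too, and is an equivalence on empty and on contractible ones. Both sides satisfy descent for the cover by open stars. Hence (4) is an equivalence.

Taking global sections gives $\mathrm{Map}_*(T^B,C)\simeq\Gamma(B,\theta^*\widetilde{\mathcal A})$. For framed tangles, $B$ is the contractible space of paths starting at the plane $0\times\mathbb R^d\in V_0$. Sections are determined by their value at the constant path. By Lemma 7, that value is evaluation at the point. ∎

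*Proof of Corollary B.* Let $B_k$ be the restriction of a fibration $B\to BO(d)$ to $\mathrm{Gr}_d(\mathbb R^{d+k})$. The bordism category is $\mathrm{colim}_k\,\mathrm{Tang}^{B_k}_{d,d+k}$, and its symmetric monoidal structure restricts to the $E_k$-structures. Since $E_\infty=\mathrm{colim}_kE_k$,
$$\mathrm{Map}_{E_\infty}(\mathrm{Bord}^B_d,\mathcal A)\simeq\lim_k\mathrm{Map}_{E_k}(\mathrm{Tang}^{B_k}_{d,d+k},\mathcal A).$$

In the framed case we may replace the $B_k$ by the path spaces of the finite Grassmannians, which have the same colimit. By Theorem A, the tower is then constant with value $\mathcal A^\simeq$.

In general, Theorem A shows that the right-hand side takes colimits in $B$ to limits. It is therefore represented by a local system on $BO(d)$, whose fibre is the framed value. ∎

## 7. Proof of Theorem C

Define the sheaf of labellings $\mathcal L_s$ as the pullback of $\mathcal L$ along the graph of $s$. Put
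$$V_s=\{(x,s(x)A):\|A-1\|<1\}.$$
By Theorem 4 and (F3), $\mathcal L|_{V_s}$ is pulled back from $U$. So $\mathcal L(V_s)\simeq\mathcal L_{s'}(U)$ for every framing $s'$ with graph in $V_s$, including $s$ itself.

A labelling is therefore a multisimplicial map $N(V_s)\to C$. An admissible cube is a point of degree $(1,\dots,1)$, and grids of higher degree express composition. This proves (2).

Given a homotopy of framings, extend it constantly to all times and pull $\mathcal L$ back to $U\times\mathbb R$. By Theorem 4 and (F3), the result is pulled back from $U$. This gives the equivalence in (3).

For invariance, restrict to a relatively compact neighbourhood of the moving cube. Divide the isotopy into short steps, during each of which the framings stay in one $V_s$. On such a step, the transported labelling is a single map $N(V_s)\to C$, and the cubes form a path in $N(V_s)$. Their values form a path in $C$. This proves (3).

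For (1), choose a convex chart $U'$ in which the diagram is the product of a fan in $\mathbb R^k$ with $S=\mathbb R^{n-k}$. By (3), we may assume that the framing is a constant matrix $A$, with every $A\mathbb R^l$ in general position to the span of every cone. Let $\Omega$ be a small convex neighbourhood of $A$. Labellings of $U'$ and of $U'\setminus S$ are maps to $C$ from
$$N=N(U'\times\Omega)\qquad\text{and}\qquad N'=N((U'\setminus S)\times\Omega).$$

Here $\Sigma_l$ is the preimage of the strata of codimension at least $l$. So $\Sigma_{k+1}=\emptyset$, and we set the degrees in the directions $>k$ to zero.

For two points $x,c$ of a box, $\varphi(x)-\varphi(c)=\bar A(x-c)$ for some $\bar A\in\Omega$. So the box meets $\varphi^{-1}S$ in at most one point $c$. For the same reason, if $l\le k$, the plane $c+\mathbb R^l$ meets $\Sigma_l$ within the box only at $c$. In each degree, $N$ is thus the disjoint union of $N'$ and one piece for each cell that might contain $c$.

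Each of these pieces is weakly contractible. The possible pairs $(\varphi,c)$ form a contractible space, so fix such a pair. Given a compact family of admissible grids, scale the cuts towards $c$ in the directions $k,k-1,\dots,1$ in turn, by factors $\varepsilon_k\ll\dots\ll\varepsilon_1\ll1$. When we scale in direction $l$, the box is already so thin in the later directions that it meets $\Sigma_l$ only very near $c$. So the cuts stay admissible. The family ends in a convex set of admissible grids.

As in Lemma 7, these pieces correspond to the simplices of $\square^k$ outside its boundary. Choosing one cell around a point of $S$ therefore gives a levelwise equivalence
$$N'\cup_{\partial\square^k}\square^k\simeq N .$$
So extending a labelling across $S$ means filling a prescribed map $\partial\square^k\to C$. This is the choice of a $k$-morphism with prescribed source and target, or of an object when $k=0$. ∎
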